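\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newcommand{\df}{{d_f}}
\newcommand{\dw}{{d_w}}
\newcommand{\E}{\mathcal E}
\newcommand{\F}{\mathcal D}
\newcommand{\HH}{\mathcal H}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\Sq}{\mathcal S}
\newcommand{\Ar}{\mathcal A}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\R}{\mathbb R}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}
\title{The Kato square root problem for anomalous diffusions}
\author{Claude}
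\date{Autonomous unpublished manuscript}
\begin{abstract}
We settle the Kato square root problem for the class of spaces with sub-Gaussian heat kernel estimates. The answer is negative for every walk dimension $\dw>2$, even for complex scalar coefficients close to $1$. However, on every Ahlfors regular space in this class the estimate holds up to an arbitrary iterated logarithm, and on post-critically finite fractals it holds exactly. The general estimate rests on the version of Davies' method due to Murugan and Saloff-Coste.
\end{abstract}
\maketitle

\section{Introduction}
Let $L$ be the operator associated with a sectorial form. The square root problem of Kato \cite{Kat} asks whether the domain of $L^{1/2}$ is the domain of the form. For symmetric forms this follows from the spectral theorem, and for abstract forms it is false \cite{Mc1}. For $L=-\operatorname{div}A\nabla$ on $\R^n$ with bounded, measurable, complex coefficients, it was proved in \cite{CMM} for $n=1$, and by Auscher, Hofmann, Lacey, McIntosh and Tchamitchian \cite{AHLMT} for all $n$. Later work covers Muckenhoupt weights \cite{CR}, Lie groups \cite{BEM}, manifolds with lower bounds on Ricci curvature and injectivity radius \cite{AMR}, and locally cylindrical manifolds \cite{BR}.

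All these proofs work at scales where time is the square of distance. We know of no result for anomalous diffusions, even on the Sierpi\'nski gasket. Two tools of the Euclidean proof are missing there.
\begin{enumerate}[(a)]
\item Off-diagonal estimates for complex coefficients are obtained by conjugating with a Lipschitz weight. On fractals the energy measure is typically singular \cite{KM}, so no such weight exists. The usual probabilistic substitutes require real coefficients.
\item The gradient of a function is compared with constant vector fields. A fractal has no such fields.
\end{enumerate}
In this paper we determine what remains of the square root estimate for anomalous diffusions.

Our starting point is the way Murugan and Saloff-Coste \cite{MS} overcame (a) for the heat semigroup. They perturb by $e^{\lambda\phi}$, where $\phi$ is an average of cutoff functions over thin annuli, and they let the number of annuli grow with $\lambda$. The energy of the weight is then absorbed by the form. This absorption does not use positivity, so it survives for complex coefficients. The same cutoff functions show that, at scales much smaller than its own, the resolvent takes values very close to spaces of bounded dimension. These spaces replace the constant fields in (b). A second average over thin annuli arranges them in a tree, and an estimate over $n$ scales is reduced to one over $\log n$ scales.

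We now describe the setting; see \cite{FOT} for Dirichlet forms. Let $(M,d)$ be a complete metric space with a Radon measure $\mu$ such that
\begin{equation}\label{V}\tag*{$\operatorname{V}(\df)$}
C^{-1}r^\df\le\mu(B(x,r))\le Cr^\df,\qquad x\in M,\quad 0<r<\diam M .
\end{equation}
Let $(\E,\F)$ be a strongly local, regular Dirichlet form on $L^2(M,\mu)$, extended to complex functions. We write $\E(f)=\E(f,f)$, denote the energy measure by $\Gamma(f)$, and use quasi-continuous versions. For $O$ open, $\F_c(O)$ is the set of $f\in\F$ with compact support in $O$.

\begin{definition}
Let $\dw\ge2$. The Poincar\'e inequality holds if there are $C,\kappa\ge2$ such that, for all balls $B=B(x,r)$ and all $f\in\F$,
\begin{equation}\label{PI}\tag*{$\operatorname{PI}(\dw)$}
\int_B|f-f_B|^2\,d\mu\le Cr^\dw\,\Gamma(f)(\kappa B).
\end{equation}
The cutoff Sobolev inequality holds if for every such ball there is a continuous $\phi\in\F$ with $\one_B\le\phi\le\one_{2B}$ such that, for all $f\in\F$,
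\begin{equation}\label{CS}\tag*{$\operatorname{CS}(\dw)$}
\int|f|^2\,d\Gamma(\phi)\le C\,\Gamma(f)(\kappa B)+Cr^{-\dw}\int_{\kappa B}|f|^2\,d\mu .
\end{equation}
\end{definition}
Under \ref{V}, these inequalities characterize the sub-Gaussian upper bound and near-diagonal lower bound on the heat kernel, with walk dimension $\dw$ (see \cite{AB,GHL,EB}). They hold on Sierpi\'nski gaskets and carpets.

There is a Hilbert space $\HH$ of vector fields, on which bounded Borel functions act by multiplication, and a linear map $\nabla:\F\to\HH$ that obeys the Leibniz and chain rules and satisfies $\norm{\one_E\nabla f}^2=\Gamma(f)(E)$; see \cite{HRT}.

\begin{definition}
A \emph{coefficient} is a bounded operator $A$ on $\HH$ that commutes with multiplication by bounded Borel functions and satisfies $\re\ip{AF}{F}\ge c_A\norm F^2$ for some $c_A>0$. We denote by $L$ the operator on $L^2(M,\mu)$ of the form $\fa(f,g)=\ip{A\nabla f}{\nabla g}$, $f,g\in\F$.
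\end{definition}
For instance, $A$ may be a bounded complex function with real part bounded below by a positive constant. The square root estimate reads
\begin{equation}\label{K}\tag{K}
\operatorname{Dom}(L^{1/2})=\F,\qquad C^{-1}\norm{L^{1/2}u}_2^2\le\E(u)\le C\norm{L^{1/2}u}_2^2 .
\end{equation}
For a weight $\omega$ on $(0,\infty)$, set
\[
\Sq_\omega(u)=\int_0^\infty\norm{t^{1/2}L(1+tL)^{-1}u}_2^2\;\omega(t)\,\frac{dt}t .
\]
Since $L$ is maximal accretive, $\Sq_1(u)$ is finite exactly on $\operatorname{Dom}(L^{1/2})$, where it is comparable to $\norm{L^{1/2}u}_2^2$ \cite{Mc2}. Thus \eqref{K} amounts to $\Sq_1\asymp\E$ on $\F$. Define the iterated logarithms
\[
\omega_1(t)=1+|\log t|,\qquad \omega_{m+1}=1+\log\omega_m .
\]
Our first theorem says that \eqref{K} can fail only by less than each of them.

\begin{theorem}\label{t-log}
Assume \ref{V}, \ref{PI} and \ref{CS}. For every coefficient $A$ and every $m\ge1$ there is $C_m$ such that
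\[
C_m^{-1}\,\Sq_{1/\omega_m}(u)\le\E(u)\le C_m\,\Sq_{\omega_m}(u),\qquad u\in\F .
\]
The constant depends on $A$ only through $\norm A$ and $c_A$.
\end{theorem}

The second says that the weight cannot be removed.

\begin{theorem}\label{t-false}
Let $\dw>2$ and $\df=\dw-1$. There is a compact space satisfying \ref{V}, \ref{PI} and \ref{CS} with the following property. For every $\varepsilon\in(0,1/2]$ there is a complex function $A$ with $|A-1|\le\varepsilon$ for which both inequalities in \eqref{K} fail. In particular, $\operatorname{Dom}(L^{1/2})\neq\F$.
\end{theorem}

The third covers the Sierpi\'nski gasket and the Vicsek set.

\begin{theorem}\label{t-pcf}
Let $M$ be a connected post-critically finite self-similar set with a regular harmonic structure with weights $(\rho_i)$. Let $\mu$ be the self-similar measure with weights $\rho_i^\df$, where $\sum\rho_i^\df=1$. Then \eqref{K} holds for every coefficient $A$.
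\end{theorem}

\begin{remark}
For real scalar coefficients, heat kernel estimates and \eqref{K} are both stable under bounded perturbations. By Theorem \ref{t-false}, sub-Gaussian estimates do not ensure that the Riesz transform $\nabla L^{-1/2}$ stays bounded on $L^2$ under a small complex perturbation.
\end{remark}

\section{Square function estimates using Davies' method}
The hypotheses of Theorem \ref{t-log} are in force in this section. By \ref{CS} and truncation, multiplication by the cutoff functions below preserves $\F$.

\subsection{Averaged cutoff functions}
For $E\subset M$ let $E^s=\{x:d(x,E)<s\}$.

\begin{lemma}\label{l-cut}
Let $E$ be bounded, $s>0$, and $m\ge1$ an integer. There is a continuous $\phi\in\F_c(E^s)$ with $0\le\phi\le1$ and $\phi=1$ near $E$ such that, for all $f\in\F$,
\[
\int|f|^2\,d\Gamma(\phi)\le\frac{C}{m^2}\,\Gamma(f)(E^s)+\frac{Cm^{\dw-2}}{s^\dw}\int_{E^s}|f|^2\,d\mu .
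\]
\end{lemma}
\begin{remark}
For balls this is \cite[Lemma 2.1]{MS}, which refines \cite[Lemma 5.1]{AB}. The averaging argument is attributed in \cite{MS} to Barlow.
\end{remark}
\begin{proof}
Let $\rho=s/(4\kappa m)$ and $s_i=4\kappa i\rho$ for $0\le i<m$. Choose a maximal $\rho$-separated subset of $\{d(\cdot,E)\le s_i\}$. Let $\phi_i$ be the maximum, over its points $z$, of the cutoff functions of the balls $B(z,\rho)$.

The measure $\Gamma(\phi_i)$ is carried by $\{s_i<d(\cdot,E)\le s_i+2\rho\}$. It is bounded by the sum of the energy measures of those cutoff functions for which $d(z,E)\ge s_i-2\rho$. The corresponding balls $B(z,\kappa\rho)$ lie in $E^s$, have bounded overlap, and are disjoint for distinct $i$. Put $\phi=m^{-1}\sum\phi_i$. Then $\Gamma(\phi)=m^{-2}\sum\Gamma(\phi_i)$, and it remains to sum \ref{CS} over these balls.
\end{proof}

\subsection{Estimates on the perturbed resolvent}
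For $F\in\HH$ and $t>0$, let $w\in\F$ be the solution of
\begin{equation}\label{e-w}
\ip wg+t\,\fa(w,g)=t\ip{AF}{\nabla g},\qquad g\in\F,
\end{equation}
and set $\Theta_tF=t^{-1/2}w$. Then
\begin{equation}\label{e-basic}
\norm{\Theta_tF}_2^2+\E(w)\le C\norm F^2,\qquad \Theta_t\nabla u=t^{1/2}L(1+tL)^{-1}u .
\end{equation}

\begin{lemma}\label{l-dav}
Let $E$ be a bounded Borel set, $s,t>0$, and $\tau=s\,t^{-1/\dw}$.
\begin{enumerate}[\rm(i)]
\item If $AF\perp\nabla\F_c(E^s)$, then $\norm{\one_E\Theta_tF}_2\le Ce^{-c\tau}\norm F$.
\item If $F=\one_EF$, then $\norm{\one_{M\setminus E^s}\Theta_tF}_2\le Ce^{-c\tau}\norm F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\lambda=c\tau$. By \eqref{e-basic} we may assume $\lambda\ge1$. As in \cite{MS}, we take $\phi$ from Lemma \ref{l-cut} with $m=\lceil C_1\lambda\rceil$. Put $\psi=\lambda\phi$ in case (i) and $\psi=\lambda(1-\phi)$ in case (ii), and let $v=e^\psi w$. If $C_1$ is large and then $c$ is small,
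\begin{align*}
\re\fa(w,e^{2\psi}w)&=\re\ip{A(\nabla v-v\nabla\psi)}{\nabla v+v\nabla\psi}\\
&\ge\frac{c_A}2\E(v)-C\lambda^2\int|v|^2\,d\Gamma(\phi)
\ge-C\frac{\lambda^\dw}{s^\dw}\norm v_2^2\ge-\frac{\norm v_2^2}{2t}.
\end{align*}
In both cases $\ip{AF}{\nabla(e^{2\psi}w)}=\ip{AF}{\nabla w}$. So \eqref{e-w} with $g=e^{2\psi}w$ gives $\norm v_2^2\le Ct\norm F^2$. Finally, $\psi=\lambda$ on the set where $w$ is to be estimated.
\end{proof}

For $O$ open, let $\HH(O)$ be the closure of the set of fields $\one_O\nabla h$, where $h\in\F$ satisfies $\fa(g,h)=0$ for all $g\in\F_c(O)$. Note that $A^*\HH(O)\perp\nabla\F_c(O)$, and that $\one_{O'}\HH(O)\subset\HH(O')$ if $O'\subset O$.

\begin{lemma}\label{l-dim}
There is $N$ with the following property. For every ball $B$ and every $\delta=3^{-k}$, $k\ge1$, there is a subspace $V\subset\HH(B)$ with $\dim V\le N$ and
\[
\dist(\one_B\xi,V)\le\delta^{\df+1}\norm\xi\qquad\text{for all }\xi\in\HH(\delta^{-1}B).
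\]
\end{lemma}
\begin{proof}
Let $B$ have radius $r$, and let $h$ be as in the definition of $\HH(3B)$. Take $\phi$ from Lemma \ref{l-cut} with $E=B$ and $s=r$. Testing with $g=\phi^2h$ gives
\[
\Gamma(h)(B)\le C\int|h|^2\,d\Gamma(\phi)\le\frac C{m^2}\Gamma(h)(2B)+\frac{Cm^{\dw-2}}{r^\dw}\int_{2B}|h|^2\,d\mu .
\]
Cover $2B$ by the balls of radius $\sigma r$ centered at a maximal $\sigma r$-separated subset, with $\sigma<1/\kappa$. If $h$ has mean zero on each of them, \ref{PI} bounds the last integral by $C(\sigma r)^\dw\Gamma(h)(3B)$. Given $\eta>0$, choose $m$ large and then $\sigma$ small. We find that the contraction $\one_B:\HH(3B)\to\HH(B)$ has norm at most $\eta$ on a subspace of codimension at most $N_\eta$, where $N_\eta$ does not depend on $B$.

This contraction is therefore compact, and with $N=2N_\eta$ the product of its first $N$ singular values is at most $\eta^{N/2}$. This product is submultiplicative, being the norm of the $N$th exterior power. So the $N$th singular value of $\one_B:\HH(3^kB)\to\HH(B)$ is at most $\eta^{k/2}$. Take $\eta=9^{-\df-1}$.
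\end{proof}
\begin{remark}
The argument is modeled on the dimension bounds for harmonic functions of polynomial growth in \cite{CM,Kle}. What matters is that $N$ does not depend on $\delta$.
\end{remark}

\subsection{A local $Tb$ lemma}
Let $\Omega_0\supset\dots\supset\Omega_{J+1}$ be Borel sets. Let $\QQ_j$ be a finite Borel partition of $\Omega_j$, each member of $\QQ_{j+1}$ lying in a member of $\QQ_j$. For $Q\in\QQ_j$ let $U(Q)\subset\one_Q\HH$ have dimension at most $N$. Let $\Pi_j$ be the orthogonal projection onto $U_j=\bigoplus_{Q\in\QQ_j}U(Q)$, and put $E_j=\one_{\Omega_j\setminus\Omega_{j+1}}$.

\begin{lemma}\label{l-tb}
For $0\le j\le J$, let $T_j=T_j\Pi_j$ be a bounded operator from $\HH$ to a Hilbert space such that $T_j^*T_j$ commutes with $\one_Q$ for all $Q\in\QQ_j$. Suppose that, for $0\le j\le J$,
\begin{enumerate}[\rm(i)]
\item $\norm{(\one_{\Omega_{j+1}}-\Pi_{j+1})\Pi_j}\le1/(J+1)$;
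\item for each $x\in U_j$ there is $v\in\HH$ with $\Pi_jv=x$ and $\norm v^2+\sum_{k\ge j}\norm{T_kv}^2\le\tau\norm x^2$, where $\tau\ge1$.
\end{enumerate}
Then $\sum_j\norm{T_jF}^2\le C_N\tau^{2N}\norm F^2$ for all $F\in\HH$.
\end{lemma}
\begin{remark}
Hypothesis (ii) is a test function condition of the kind used in \cite{AHLMT}. The Bellman function and the polynomial interpolation below are adapted from the matrix Carleson embedding theorem of Culiuc and Treil \cite{CT}.
\end{remark}
\begin{proof}
Let $R_j=(1+\sum_{k\ge j}T_k^*T_k)^{-1}$, so that $R_{J+1}=1$. Two applications of the resolvent identity give
\begin{equation}\label{e-R}
R_{j+1}-R_j=R_jT_j^*(1+T_jR_{j+1}T_j^*)T_jR_j\ge R_jT_j^*T_jR_j .
\end{equation}
The operator $S_j=\Pi_jR_j|_{U_j}$ preserves each $U(Q)$. For $x$ and $v$ as in (ii),
\[
\norm x^4=|\ip vx|^2\le\ip{R_j^{-1}v}v\ip{R_jx}x\le\tau\norm x^2\ip{S_jx}x .
\]
Hence $\tau^{-1}\le S_j\le1$.

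Fix $s\in\{1,\dots,N\}$, and set
\[
\Phi_j(y)=2\re\ip Fy-\ip{(1+s(1-R_j))y}y,\qquad b_j=\max_{U_j}\Phi_j\in[0,\norm F^2].
\]
The maximum is attained at $y_j=y_j(s)=(1+s(1-S_j))^{-1}\Pi_jF$, and $\norm{y_j}\le\norm F$. By (i), $y_j$ is within $\norm F/(J+1)$ of $\Pi_{j+1}y_j+E_jy_j$. These two vectors are orthogonal, and $R_{j+1}$ fixes the second. Together with \eqref{e-R}, this yields
\[
b_j+s\norm{T_jS_jy_j}^2\le\Phi_{j+1}(y_j)\le b_{j+1}+\norm{E_jF}^2+\frac{C_N}{J+1}\norm F^2 .
\]
Summing over $j$, we obtain
\begin{equation}\label{e-bell}
\sum_j\norm{T_jS_jy_j(s)}^2\le C_N\norm F^2,\qquad s=1,\dots,N .
\end{equation}
On $U(Q)$, the adjugate of $H(s)=1+s(1-S_j)$ is a polynomial in $s$ of degree less than $N$, and $H(-1)=S_j$. Lagrange interpolation gives
\[
S_j^{-1}=\sum_{s=1}^Nc_s\,\frac{\det H(s)}{\det H(-1)}\,H(s)^{-1}\qquad\text{on }U(Q),
\]
where $c_s$ depends only on $s$ and $N$. So $T_j\one_QF$ is a combination of the vectors $T_j\one_QS_jy_j(s)$ with coefficients bounded by $C_N\tau^N$. Now sum the squared norms over $Q$ and $j$, and use \eqref{e-bell}.
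\end{proof}

\subsection{From $n$ scales to $\log n$ scales}
For real $n\ge1$, define $K(n)\ge1$ by
\[
K(n)^2=1+\sup_{T>0}\ \sup_{\norm F=1}\int_{e^{-n}T}^T\norm{\Theta_tF}_2^2\,\frac{dt}t .
\]
The function $K^2$ is increasing and subadditive, and $K(n)^2\le Cn$ by \eqref{e-basic}.

\begin{prop}\label{p-rec}
With $N$ as in Lemma \ref{l-dim}, $K(n)\le C\,K(1+\log n)^{2N}$ for all $n\ge1$.
\end{prop}
\begin{proof}
If $M$ is bounded, the solution of \eqref{e-w} has mean zero, so $\norm{\Theta_t}^2\le C(\diam M)^\dw/t$ by \ref{PI}. We may therefore assume $T\le(\diam M)^\dw$. We may also assume that $F$ is supported in a bounded Borel set $E$.

Let $\delta$ be the largest power of $1/3$ below $c_0/n$, where $c_0$ is a small constant. Put $J=\lceil n\rceil$, $r_j=\delta^{5j}r_0$ and
\[
I_j=[(\delta^3r_j)^\dw,(\delta^2r_j)^\dw],\qquad D_jF=(\Theta_tF)_{t\in I_j}\in L^2\Big(I_j\times M,\frac{dt}t\,d\mu\Big).
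\]
The intervals $I_0,\dots,I_J$ for the five choices $r_0=\delta^{i-2}T^{1/\dw}$, $0\le i\le4$, cover $[e^{-n}T,T]$. Moreover $\norm{D_j}\le K_0:=CK(1+\log n)$. So it suffices to prove, for each of these choices, that
\begin{equation}\label{e-goal}
\sum_{j=0}^J\norm{D_jF}^2\le CK_0^{4N}\norm F^2 .
\end{equation}

\emph{Step 1: averaging over thin annuli.} Let $Z_j$ be a maximal $r_j$-separated subset of $E$. For $\theta\in[1,2]$, let $\Omega(\theta)$ be the set of $x\in E$ such that
\[
|d(x,z)-\theta r_j|>3\delta r_j\qquad\text{for all }z\in Z_j,\ 0\le j\le J+1 .
\]
For fixed $x\in E$, each $j$ excludes a set of $\theta$ of measure at most $C\delta$. Hence $p=\int_1^2\one_{\Omega(\theta)}\,d\theta\ge1/2$ on $E$. Since $F=\int_1^2\one_{\Omega(\theta)}p^{-1}F\,d\theta$, we may fix $\theta$ and assume that $F$ is supported in $\Omega(\theta)$.

Define open sets $\Omega_j$ inductively. A point $x$ belongs to $\Omega_j$ if
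\[
d(x,Z_j)<\theta r_j,\qquad \min_{z\in Z_j}|d(x,z)-\theta r_j|>\delta r_j,\qquad d(x,M\setminus\Omega_{j-1})>\delta r_{j-1},
\]
the last condition being omitted for $j=0$. By induction, $B(x,2\delta r_j)\subset\Omega_j$ for $x\in\Omega(\theta)$. Let $\QQ_j$ partition $\Omega_j$ according to the set $\{z\in Z_j:d(x,z)<\theta r_j\}$. Its members are open and at mutual distance at least $2\delta r_j$. Each $Q\in\QQ_j$ lies in a ball $B_Q=B(z,2r_j)$ with $z\in Z_j$, and each such ball is used a bounded number of times. If $Q'\in\QQ_{j+1}$, then $\delta^{-1}B_{Q'}$, which has radius $2\delta^4r_j$, lies in a single member of $\QQ_j$.

\emph{Step 2: spaces of bounded dimension.} Let $U(Q)=A^*\one_QV$, where $V$ is given by Lemma \ref{l-dim} for $B_Q$. Then $U_j\perp\nabla\F_c(\Omega_j)$. The balls $\delta^{-1}B_{Q'}$, $Q'\in\QQ_{j+1}$, overlap at most $C\delta^{-\df}$ times. Therefore Lemma \ref{l-dim} gives
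\begin{equation}\label{e-nest}
\norm{(\one_{\Omega_{j+1}}-\Pi_{j+1})\Pi_j}\le C\delta .
\end{equation}
We claim that also
\begin{equation}\label{e-range}
\norm{(\one_{\Omega_{j+1}}-\Pi_{j+1})\Theta_t^*}\le C\delta,\qquad t\in I_j .
\end{equation}
Indeed, $\Theta_t^*g=t^{1/2}A^*\nabla w$ with $w=(1+tL^*)^{-1}g$, and $t\E(w)+t^2\norm{L^*w}_2^2\le C\norm g_2^2$. Choose balls $B_i$ of radius $\rho=4\delta^4r_j$ with bounded overlap such that each $\delta^{-1}B_{Q'}$ lies in one of them. By \ref{V}, a function $f\in\F_c(B_i)$ vanishes on half of $CB_i$. So $\norm f_2^2\le C\rho^\dw\E(f)$ by \ref{PI}. The Lax--Milgram lemma now gives $w=h_i+f_i$, where $\one_{B_i}\nabla h_i\in\HH(B_i)$ and
\[
t\sum_i\E(f_i)\le Ct\rho^\dw\sum_i\norm{\one_{B_i}L^*w}_2^2\le C\delta^2\norm g_2^2 .
\]
The sets $Q'$ are disjoint, so the $f_i$ contribute at most $C\delta\norm g_2$. Applying Lemma \ref{l-dim} to the $h_i$, as for \eqref{e-nest}, proves \eqref{e-range}.

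\emph{Step 3: localization.} The sets $Q^{\delta r_j}$, $Q\in\QQ_j$, are disjoint. Put
\[
T_j=\sum_{Q\in\QQ_j}\one_{Q^{\delta r_j}}D_j\one_Q\Pi_j .
\]
Then $\norm{T_j}\le K_0$, and $T_j^*T_j$ commutes with each $\one_Q$. The difference $D_j\Pi_j-T_j$ consists of the part of $D_j\Pi_j$ outside $\Omega_j^{\delta r_j}$ and of $\sum_{Q\ne\tilde Q}\one_{\tilde Q^{\delta r_j}}D_j\one_Q\Pi_j$. This sum is four times the average, over all subfamilies $\mathcal P\subset\QQ_j$, of the same sum restricted to $Q\in\mathcal P$, $\tilde Q\notin\mathcal P$. Lemma \ref{l-dav}(ii), applied to $\Omega_j$ and to $\bigcup\mathcal P$, gives $\norm{D_j\Pi_j-T_j}\le C\delta$.

Let $P_j=\Pi_j+\one_{M\setminus\Omega_j}$, an orthogonal projection. By \eqref{e-nest},
\[
\norm{(P_{j+1}-P_j)G}^2\le\norm{P_{j+1}G}^2-\norm{P_jG}^2+C\delta\norm G^2 .
\]
We have $\one_{\Omega_j}-\Pi_j=(P_{j+1}-P_j)+(\one_{\Omega_{j+1}}-\Pi_{j+1})$. Using \eqref{e-range} and $J\delta\le C$, we conclude that
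\begin{equation}\label{e-comp}
\sum_{j=0}^J\norm{D_j\one_{\Omega_j}G-T_jG}^2\le CK_0^2\norm G^2,\qquad G\in\HH .
\end{equation}

\emph{Step 4: test functions.} Let $x\in U_j$, and let $W$ be the closure of $\nabla\F_c(\Omega_j)$. By the Lax--Milgram lemma there is $v\in x+W$ with $Av\perp W$ and $\norm v\le C\norm x$. Since $U_j\perp W$, we have $\Pi_jv=x$.

Let $k>j$. The function $T_kv$ is supported in $\Omega_k^{\delta r_k}$, whose $\delta r_k$-neighborhood lies in $\Omega_{k-1}$. Write $\one_{\Omega_k}v=\one_{\Omega_{k-1}}v-E_{k-1}v$, and apply Lemma \ref{l-dav}(i) to the first term. This gives
\[
\norm{T_kv}\le\norm{D_k\one_{\Omega_k}v-T_kv}+C\delta\norm v+K_0\norm{E_{k-1}v}.
\]
By \eqref{e-comp} and $\norm{T_j}\le K_0$, hypothesis (ii) of Lemma \ref{l-tb} holds with $\tau=CK_0^2$. Hypothesis (i) follows from \eqref{e-nest} if $c_0$ is small. The lemma and \eqref{e-comp} with $G=F$ yield \eqref{e-goal}.
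\end{proof}

\subsection{Proof of Theorem \ref{t-log}}
Apply Proposition \ref{p-rec} $m$ times, and then the bound $K(n)^2\le Cn$. We get $K(n)^2\le C_m\,\omega_{m+1}(e^n)^{a}$ for some $a=a(m,N)$. The set $\{\omega_m\le2^i\}$ is an interval $\{|\log t|\le n_i\}$ on which $\omega_{m+1}\le1+i$. Hence
\[
\Sq_{1/\omega_m}(u)\le C_m\sum_{i\ge1}2^{-i}(1+i)^a\,\E(u),
\]
which is the first inequality.

The function $t\mapsto\ip{L(1+tL)^{-1}u}u$ tends to $\fa(u,u)$ as $t\to0$ and to $0$ as $t\to\infty$. Its derivative is $-\ip{L(1+tL)^{-1}u}{L^*(1+tL^*)^{-1}u}$. Thus, for any weight $\omega$,
\begin{equation}\label{e-dual}
c_A^2\,\E(u)^2\le\Sq_\omega(u)\,\Sq^*_{1/\omega}(u),
\end{equation}
where $\Sq^*$ corresponds to $A^*$. So the first inequality for $A^*$ implies the second for $A$. \qed

\section{The exact estimate for resistance forms}
\subsection{Point sources}
In this section $M$ is compact and connected, $\F\subset C(M)$, and $d$ is the resistance metric:
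\[
d(x,y)=\sup\{|u(x)-u(y)|^2:\E(u)\le1\}.
\]
We put $\dw=\df+1$ and write $t=s^\dw$. Part (i) of the next lemma is standard (compare \cite{BCK}).

\begin{lemma}\label{l-res}
Assume \ref{V}.
\begin{enumerate}[\rm(i)]
\item \ref{PI} and \ref{CS} hold, and if $d(x,y)\le r$, then
\begin{equation}\label{e-mor}
|u(x)-u(y)|^2\le Cr\,\Gamma(u)(B(x,Cr)).
\end{equation}
\item Let $r\le1$, and let $\nu$ be a measure giving mass at most $C$ to each ball of radius $r$. If $|\fa(u,g)|^2\le Cr^{-1}\E(u)\int|g|^2\,d\nu$ for all $g\in\F$, then $\norm{\Theta_t\nabla u}_2^2\le C(s/r)\E(u)$ for $s\le r$.
\end{enumerate}
\end{lemma}
\begin{proof}
Cover $\{r\le d(x,\cdot)\le2r\}$ by boundedly many balls $B(y_i,r/32)$ centered in it. Choose real $g_i$ with $g_i(x)=1$, $g_i(y_i)=0$ and $\E(g_i)\le2/r$. Then $\min g_i$ is at most $1/4$ on the annulus and at least $3/4$ on $B(x,r/32)$. Truncation and locality give a cutoff function for $B(x,r/32)\subset B(x,r)$ with energy at most $C/r$. Taking maxima of such functions, we get one for $B\subset2B$, for any ball $B$ of radius $r$.

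For \eqref{e-mor} we may assume $0\le u\le1$, $u(x)=1$ and $u(y)=0$. Let $\phi$ be the cutoff function of $B(x,\lambda r)$. Then
\[
1\le r\E(\phi u)\le2r\,\Gamma(u)(B(x,2\lambda r))+C/\lambda ,
\]
and we take $\lambda$ large. Inequality \eqref{e-mor} implies \ref{PI} and
\[
|g(x)|^2\le Cs\Big(\Gamma(g)(B(x,Cs))+s^{-\dw}\int_{B(x,s)}|g|^2\,d\mu\Big),\qquad s\le C\diam M .
\]
Together with $\E(\phi)\le C/r$, this gives \ref{CS}. Integrating it against $\nu$ gives $\int|g|^2\,d\nu\le Cs(\E(g)+t^{-1}\norm g_2^2)$ for $s\le r$. Then (ii) follows from \eqref{e-w} with $g=w$.
\end{proof}

Large scales are handled by the following consequence of \eqref{e-basic}:
\begin{equation}\label{e-kf}
\norm{\Theta_t\nabla u}_2^2\le Ct^{-1}\norm{\tilde u}_2^2+C\E(u-\tilde u),\qquad \tilde u\in\F .
\end{equation}
We say that $u$ \emph{lives at scale $r$} if $\norm{\Theta_t\nabla u}_2^2\le C\min(s/r,r/s)\E(u)$ for all $s>0$. If $u_k$ lives at scale $r_k$, with uniform constants, and $r_{k+1}\le r_k/2$, then the Cauchy--Schwarz inequality gives
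\begin{equation}\label{e-schur}
\Sq_1\Big(\sum_ku_k\Big)\le C\sum_k\E(u_k).
\end{equation}

\subsection{Proof of Theorem \ref{t-pcf}}
We use these standard facts (see \cite[Chapters 3 and 4]{Kig}). Condition \ref{V} holds in the resistance metric. The cells with resistance weight of order $2^{-j}$ form nested decompositions of $M$. They have diameter at most $C2^{-j}$, have boundedly many boundary points, and meet only at those points. A ball of radius $2^{-j}$ meets boundedly many of them. If $V_j$ is the set of all their boundary points, a function $g$ on $V_j$ has an extension with energy at most $C2^j\sum_{V_j}|g|^2$. Recall also that energy measures of strongly local forms have no atoms.

Let $\QQ_j$ be the partition of $\Omega_j=M\setminus V_j$ into cells, and let $W_j=\{\nabla g:g|_{V_j}=0\}$. Let $G_jF$ be the element of $W_j$ with $A(F-G_jF)\perp W_j$. The operators $D_j=G_j-G_{j+1}$ are uniformly bounded and commute with $\one_Q$ for $Q\in\QQ_j$. Put
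\[
U(Q)=\{\one_QA^*\nabla h:\ h\in\F,\ A^*\nabla h\perp W_j\}.
\]
Its dimension is at most the number of boundary points of $Q$. Moreover $U_j\subset U_{j+1}$ and $U_j\perp W_j$.

The range of $D_j^*$ consists of fields $A^*\nabla h$ orthogonal to $W_{j+1}$, so $D_j=D_j\Pi_{j+1}$. With $T_j=D_j\Pi_j$ we therefore have $\sum_j\norm{(D_j-T_j)F}^2\le C\norm F^2$. For $x\in U_j$, the field $v=x-G_jx$ satisfies $\Pi_jv=x$ and $D_kv=0$ for $k\ge j$. So Lemma \ref{l-tb} applies for every $J$ with $\tau=C$, and
\[
\sum_{j\ge0}\norm{D_jF}^2\le C\norm F^2 .
\]

Let $u\in\F$. Since $\bigcap W_j=\{0\}$, we have $G_j\nabla u\to0$. Hence $\nabla u=\sum_{j\ge-1}\nabla u_j$, where $\nabla u_{-1}=(1-G_0)\nabla u$, and $\nabla u_j=D_j\nabla u$ with $u_j|_{V_j}=0$ for $j\ge0$. We take $u_{-1}$ with mean zero. By \eqref{e-mor}, $\norm{u_j}_2^2\le C2^{-j\dw}\E(u_j)$. Also $\fa(u_j,g)$ depends only on $g|_{V_{j+1}}$. By \eqref{e-kf} and Lemma \ref{l-res}(ii), $u_j$ lives at scale $2^{-j-1}$. Now \eqref{e-schur} gives $\Sq_1(u)\le C\E(u)$. The same holds for $A^*$, and \eqref{e-dual} gives the converse. \qed

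\subsection{Towers of networks}
We turn to Theorem \ref{t-false}. A \emph{network} is a finite connected metric graph, with energy $\int|u'|^2\,dx$. Functions on its vertices are extended linearly to the edges. In this subsection and the next, $c$ and $C$ are absolute constants.

Let $G$ be a network with degrees at most $3$. A \emph{step of size $r$} first cuts every edge into at least three pieces with lengths in $[r,2r)$, which gives a network $G^*$. It then produces a network $G'$ in one of two ways.

\smallskip
(I) Some edges of $G^*$ are replaced by scaled copies of the following networks, each of resistance $1$ between its two ends.
\begin{itemize}
\item The \emph{path}: three edges of length $1/3$ in series.
\item The \emph{tripod}: two edges of length $1/2$ in series, with a pendant edge of length $1$ at their common vertex.
\item The \emph{loop}: the path, with its middle edge replaced by two parallel edges of length $2/3$.
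\end{itemize}

(II) Some mutually disjoint branches are doubled. A \emph{branch} is a subnetwork $H$ of $G$ that meets the rest of $G$ in one vertex $p$, of degree $1$ in $H$, such that $G^*$ has two further edges $[p,x_+]$ and $[p,x_-]$ of the same length $\ell$. To double $H$ along a connected subnetwork $Y\ni p$ of $H$, we proceed as follows.
\begin{itemize}
\item Replace each vertex $y$ of $G^*$ in $Y$ by two copies $y^\pm$.
\item Replace each edge $e\subset H$ of $G^*$ that touches $Y$ by two copies $e^\pm$ of length $2|e|$. Join their midpoints by a \emph{rung} of length $|e|$.
\item Join $x_+$ to $p^+$ and $x_-$ to $p^-$ by edges of length $\ell$. Join $x_+$ to $x_-$ by an edge of length $2\ell+\gamma\ell^2$.
\end{itemize}
Here $\gamma\le2/r$ is the least energy of a function on the doubled branch that equals $1$ at $p^+$ and is odd under the exchange of copies. We call the minimizer $\zeta$. It vanishes on the edges that were not doubled.

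\smallskip
In both cases $G'$ has degrees at most $3$ and edge lengths in $[r/3,12r]$. We \emph{restrict} a function from $G'$ to the vertices of $G^*$, or of $G$, by averaging over the copies of each vertex.

Every function $w$ on $G^*$ has a unique extension to $G'$ of least energy, and \emph{this extension has the same energy as $w$}. This is clear for (I). For (II), split the extension on the branch into even and odd parts, which are orthogonal. The best even part is the lift of $w$, which has the energy of $w$ on $H$. The best odd part is $o\zeta$ for some number $o$. With $w_\pm=w(x_\pm)-w(p)$, the odd part and the three new edges contribute
\begin{multline}\label{e-odd}
\gamma o^2+\frac{(w_+-o)^2+(w_-+o)^2}\ell+\frac{(w_+-w_-)^2}{2\ell+\gamma\ell^2}\\
=\frac{w_+^2+w_-^2}\ell+\frac{2+\gamma\ell}{\ell}\Big(o-\frac{w_+-w_-}{2+\gamma\ell}\Big)^2 ,
\end{multline}
which proves the assertion and identifies $o$.

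Fix a large integer $\Lambda$. A \emph{tower} is a sequence $G_0,\dots,G_n$ in which $G_0$ is an edge of length $r_0=1$, and $G_k$ arises from $G_{k-1}$ by a step of size $r_k\le r_{k-1}/\Lambda$. We call the ends of $G_0$ \emph{terminals}, and give $X=G_n$ its resistance metric. Functions on $G_k$ are identified with their least energy extensions to $X$. For a vertex $y$ of $G_k$ or $G_k^*$, restriction from $X$ to $y$ is integration against a probability measure $m_y$. Let $\nu_k$ be the sum of the $m_y$ over the vertices of $G_k$.

\begin{lemma}\label{l-geo}
If $\Lambda$ is large, every tower has the following properties, for $1\le k\le n$.
\begin{enumerate}[\rm(i)]
\item Each ball $B(x,Cr_k)$ contains the support of $m_y$ for some vertex $y$ of $G_{k-1}^*$.
\item $\nu_k(B(x,r_k))\le C$ for all $x\in X$.
\item $\diam X\le C$, and each ball of radius $\rho$ is covered by $C\Lambda$ balls of radius $C\rho/\Lambda$.
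\end{enumerate}
\end{lemma}
\begin{proof}
By appending steps that only subdivide, we may take $n$ as large as needed and consider only vertices $x$ of $G_n$. Assign to each point of $G_{k+1}$ a parent: a vertex of $G_k^*$ whose copies are within path distance $Cr_{k+1}$ of the point. We arrange that each copy of $y$ has parent $y$, and that the points with a given parent lie in boundedly many edges. Put $x_n=x$, and let $x_k$ be the parent of $x_{k+1}$.

Let $\norm\cdot_*$ be the norm dual to $\E^{1/2}$ on $X$. Since extension preserves energy, $\norm{m_y-m_{y'}}_*^2$ is the resistance $d_k(y,y')$ in $G_k$. Thus $\norm{m_{x_{k+1}}-m_{x_k}}_*^2\le Cr_{k+1}$, and summation gives $\norm{\delta_x-m_{x_k}}_*^2\le Cr_{k+1}$. It follows that
\begin{equation}\label{e-gh}
|d(x,x')^{1/2}-d_k(x_k,x_k')^{1/2}|\le Cr_{k+1}^{1/2}.
\end{equation}
Every $x'$ in the support of $m_y$ has $x'_k=y$. This proves (i) and the diameter bound.

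Testing with a tent function shows that $d_k$ is at least $c$ times the minimum of $r_k$ and the path distance in $G_k$. Fix a small $c_1$, and let $B$ be a ball of radius $\rho\in[c_1r_{k+1},c_1r_k]$; for $\rho>c_1$ take $k=0$. By \eqref{e-gh}, the points $x_k$ with $x\in B$ lie in boundedly many arcs of length $C\rho$. Hence the points $x_{k+1}$ lie in at most $C\rho/r_{k+1}$ edges of $G_{k+1}$. With $\rho=r_{k+1}$ this gives (ii).

If $\rho/\Lambda\ge r_{k+1}$, cut the arcs into $C\Lambda$ pieces of length at most $\rho/\Lambda$. Otherwise cut those edges of $G_{k+1}$ into $C\Lambda$ such pieces, and note that $r_{k+2}\le C\rho/\Lambda$. In either case \eqref{e-gh} gives (iii).
\end{proof}

\subsection{Large area at no cost in energy}
Given a tower, let $h$ be the extension of the function on $G_0$ with terminal values $0$ and $1$. Thus $\E(h)=1$.

\begin{definition}
A \emph{system} consists of a tower, a connected subnetwork $Y\subset X$ containing both terminals, and $\R^2$-valued functions $f_k$ on $G_k$, $1\le k\le n$. With $f=\sum f_k$, we require that
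\begin{enumerate}[(i)]
\item the restriction of $f_k$ to $G_{k-1}^*$ is zero;
\item $h'=0$ and $f'=0$ on $X\setminus Y$;
\item $\int_Xf'\otimes f'\,dx=I$ and $\int_{\{h'\ne0\}}f'\otimes f'\,dx\ge I/2$.
\end{enumerate}
Its \emph{area density} is $\alpha=\sum_{k<l}f_k'\wedge f_l'$, where $\wedge$ is the determinant. Its \emph{value} is $\Ar=\int_{X\setminus Y}|\alpha|\,dx$.
\end{definition}
By (i), $h,f_1,\dots,f_n$ are mutually orthogonal in energy, component by component. We call the edges in $Y$ \emph{live} and the others \emph{dead}. On a dead edge the partial sums of $f'$ trace a closed polygon, which encloses area but leaves no energy behind.

\begin{prop}\label{p-area}
There are systems of arbitrarily large value.
\end{prop}
\begin{proof}
One step with paths, and $Y=X$, gives a system of value $0$. It is enough to show that a system of value $\Ar$ yields one of value at least $\Ar+c/(1+\Ar)$. Below, $X,Y,h,f_k,f,\alpha$ refer to the given system.

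\emph{Step 1: a branch.} Cut a unit edge into $\Lambda$ equal pieces and replace one of them by a tripod with center $p$. Its pendant edge is the branch $H$, and is declared live. Until Step 4, the edges outside $H$ are only subdivided, symmetrically near $p$. Let $g$ be linear on $H$ with energy $1$, and constant elsewhere.

\emph{Step 2: iteration.} Let $q$ be a large multiple of $3$, and repeat the following $q$ times. Cut the live edges of $H$ into pieces with lengths in $[r,(1+\epsilon)r]$, and on each piece $e$ carry out the steps of the given tower, scaled by $|e|$. All other edges are only subdivided. For small $\epsilon$ and $r$, these are admissible steps of sizes $rr_k$, the cutting being part of the first one. The new live part of $H$ is the union of the copies of $Y$. It is connected and contains $p$.

To the $k$th of these steps we attach the function that equals $f_k$ times the increment of $g$ along $e$ on the copy built on $e$, and vanishes elsewhere. Let $\tilde f$ be the sum of all these functions, over all $q$ rounds, and $\tilde\alpha$ their area density.

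A function from an earlier round is linear on $e$, so on the copy built on $e$ its derivative is a multiple of $h'$. By (ii) this derivative vanishes on the dead edges of the copy. The same holds for $g$, whose energy therefore stays on live edges. Consequently $\tilde f'=0$ on all dead edges, and
\[
\int\tilde f'\otimes\tilde f'\,dx=qI,\qquad\int_{\rm dead}|\tilde\alpha|\,dx=q\Ar .
\]

After the last round, choose a point with law $|g'|^2dx$. In each round it determines an edge of $X$. These edges are independent, with law $|h'|^2dx$. Let $\xi_i$ and $a_i$ be the values of $f'/h'$ and $\alpha/(h')^2$ on the $i$th edge. At the chosen point,
\[
\tilde f'/g'=S:=\sum_i\xi_i,\qquad\tilde\alpha/(g')^2=Z:=\sum_ia_i+\sum_{i<l}\xi_i\wedge\xi_l .
\]
The $\xi_i$ have mean $\int f'h'\,dx=0$ and covariance between $I/2$ and $I$.

Write $S=S_1+S_2+S_3$, the sums over three consecutive blocks of length $q/3$. For $\eta\in(0,1)$ let $\mathcal B$ be the event $|S|\le\eta\sqrt q$. Exchanging the first two blocks preserves the law and the event $\mathcal B$, and changes $Z$ by $-2S_1\wedge S_2$. By this symmetry and the central limit theorem, for $q$ large,
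\begin{equation}\label{e-clt}
\mathbb P(\mathcal B)\le C\eta^2,\qquad\mathbb E[|Z|;\mathcal B]\ge\mathbb E[|S_1\wedge S_2|;\mathcal B]\ge c\eta^2q .
\end{equation}
The constants are absolute because of the bounds on the covariance.

\emph{Step 3: closing the polygons.} Make one step in which all pieces of the edges belonging to $\mathcal B$ are replaced by loops. In each loop declare one of the parallel edges dead. The live part remains connected. Attach to this step the function, vanishing at the ends of each loop and outside the loops, whose addition makes $\tilde f$ equal at both inner vertices to the mean of its two end values.

On each loop this multiplies the energy of $\tilde f$ by $3/2$. On the new dead edge we now have $\tilde f'=0$. The added derivative there is minus the previous sum, so $\tilde\alpha$ is unchanged by the addition. That edge carries $1/6$ of the integral of $|\tilde\alpha|$ over the replaced piece. By \eqref{e-clt},
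\begin{equation}\label{e-gain}
qI\le\int\tilde f'\otimes\tilde f'\,dx\le q(1+C\eta^4)I,\qquad\int_{\rm dead}|\tilde\alpha|\,dx\ge q(\Ar+c\eta^2).
\end{equation}

\emph{Step 4: doubling.} In a step of very small size, double $H$ along its live part. The dead edges are now the edges of $H$ that were not doubled. The remaining edges form a connected subnetwork containing the terminals. We lose an arbitrarily small part of the second integral in \eqref{e-gain}.

The functions attached so far vanish outside $H$. By \eqref{e-odd} their extensions are even, so the first integral in \eqref{e-gain} is unchanged.

Let $\tilde h$ be the function $h$ of the new tower. Before the doubling it is constant on $H$ and differs at $x_+$ and $x_-$. By \eqref{e-odd}, $\tilde h'=o\zeta'$ on the doubled branch, with $o\ne0$. Hence $\tilde h'=0$ on the dead edges. Since the live part of $H$ was connected, the maximum principle gives $\zeta>0$ at the midpoint of each $e^+$. So each rung carries a current. By Kirchhoff's law, $\zeta'\neq0$ on at least one half of each $e^\pm$. Thus $\{\tilde h'\ne0\}$ carries at least half of $\int\tilde f'\otimes\tilde f'\,dx$.

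Finally, multiply all the attached functions by the inverse square root of this matrix. We obtain a system whose value is, up to an arbitrarily small error, at least $(\Ar+c\eta^2)/(1+C\eta^4)$. Choosing $\eta^2$ to be a small multiple of $1/(1+\Ar)$ completes the proof.
\end{proof}
\begin{remark}
Doubling a space along a subset goes back to Laakso \cite{Laa} and Barlow and Evans \cite{BE}. Here it supplies a harmonic function that reaches the live part and avoids the dead part. That function is extremely small on most of the branch, which is compensated by taking $q$ large. The area measures a triangular truncation, the mechanism behind the abstract counterexample in \cite{Mc1}.
\end{remark}

\subsection{Proof of Theorem \ref{t-false}}
\emph{The space.} Since $\df>1$, iteration of Lemma \ref{l-geo}(iii) allows us to fix $\Lambda$ and $D\in(1,\df)$ such that, in every tower,
\begin{equation}\label{e-ass}
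\text{a $\sigma$-separated subset of a ball of radius $\rho\ge\sigma$ has at most $C(\rho/\sigma)^D$ points.}
\end{equation}
From now on constants may depend on $\df$. Take systems with values $\Ar_i\to\infty$. Scale the $i$th network by $2^{-i}$, call it $X_i$, join the $X_i$ in series at their terminals, and add the limit point. Resistances add across cut points, so the resulting compact space $X_\infty$ also satisfies \eqref{e-ass}.

Choose $b\in(0,1)$ with $2\cdot2^{-\df}+b^\df=1$. Take a unit segment rooted at one end, attach a segment of length $b$ at its midpoint, and repeat on each of the three resulting segments at the appropriate scale. The completion in the path metric is a compact self-similar tree, whose self-similar measure satisfies \ref{V}. A \emph{tree of size $\sigma$} is a copy with lengths multiplied by $\sigma$ and total mass $\sigma^\df$.

Let $N_0\subset N_1\subset\cdots$ be maximal $2^{-j}$-separated subsets of $X_\infty$, and $N_{-1}=\emptyset$. At each point of $N_j\setminus N_{j-1}$ attach a tree of size $2^{-j}$ by its root. Let $M$ be the resulting compact space, and $\mu$ the sum of the measures of the trees.

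A ball of radius $r$ meets boundedly many trees of size at least $r$. By \eqref{e-ass}, the smaller trees that it meets have total mass at most $C\sum_{\sigma\le r}(r/\sigma)^D\sigma^\df\le Cr^\df$, where $\sigma$ runs over powers of $2$. Its center is also within $r/2$ of a tree of size at least $cr$. Hence \ref{V} holds.

Let $\F$ consist of the continuous functions on $M$ that are absolutely continuous on all edges and segments and satisfy $\E(u)=\int|u'|^2\,dx<\infty$. The metric of $M$ is the resistance metric of $\E$. Thus convergence for $\E+\norm\cdot_2^2$ is uniform, so the form is closed. It is strongly local, and it is regular because $\F$ is an algebra that contains the constants and separates points. Lemma \ref{l-res} gives \ref{PI} and \ref{CS}. Here $\nabla u=u'$.

\emph{The coefficient.} Fix $i$ and write $X=X_i$. Rescale the $r_k$ by $2^{-i}$ and the $f_k$ by $2^{-i/2}$, so that energies and the value are unchanged. Let $f_k=(\varphi_k,\psi_k)$, $\psi=\sum\psi_k$ and $\beta=\operatorname{sign}\alpha$. Since $\int\beta\alpha\,dx\ge\Ar_i$, after exchanging the two components if necessary we have
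\begin{equation}\label{e-tri}
\Big|\sum_{k<l}\int\beta\varphi_k'\psi_l'\,dx\Big|\ge\Ar_i/2 .
\end{equation}
Let $W_k$ be the space of finite energy functions on $X$ whose restriction to $G_k$ is zero. For complex $z$ with $|z|<1$, let $u_k(z)\in\varphi_k+W_k$ solve
\[
\int_X(1+z\beta)\,u_k(z)'\,\bar w'\,dx=0,\qquad w\in W_k .
\]
It is holomorphic in $z$, with $u_k(0)=\varphi_k$, and $\E(u_k(z))\le9\E(\varphi_k)$ for $|z|\le1/2$. Its derivative $\dot u_k\in W_k$ at $z=0$ satisfies $\E(\dot u_k,w)=-\int\beta\varphi_k'\bar w'\,dx$ for $w\in W_k$.

The function $\psi_l$ is orthogonal to $W_k$ for $l\le k$ and belongs to $W_k$ for $l>k$. So the derivative at $0$ of $z\mapsto\E(\sum_ku_k(z),\psi)$ is minus the sum in \eqref{e-tri}. Since $\E(\psi)=1$, Cauchy's estimate provides $z_i$ with $|z_i|=\varepsilon$ such that the functions $u_k=u_k(z_i)$ satisfy
\begin{equation}\label{e-big}
\E\Big(\sum_ku_k\Big)\ge\varepsilon^2\Ar_i^2/4,\qquad\sum_k\E(u_k)\le9 .
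\end{equation}
Define $A=1+z_i\beta$ on the edges of $X_i$, for every $i$, and $A=1$ elsewhere. The $u_k$ vanish at the terminals. Extend them by zero to $X_\infty$, and then by a constant on each tree.

\emph{The function $u_k$ lives at scale $r=r_k$.} The number $\fa(u_k,g)$ depends only on the restriction of $g$ to $G_k$, whose energy is at most $Cr^{-1}\int|g|^2\,d\nu_k$. So Lemmas \ref{l-geo}(ii) and \ref{l-res}(ii) settle the case $s\le r$.

Let $s>r$. The restriction of $u_k$ to $G_{k-1}^*$ is zero. By Lemma \ref{l-geo}(i) and \eqref{e-mor}, $|u_k(x)|^2\le Cr\,\Gamma(u_k)(B(x,Cr))$ on $X_\infty$. By \eqref{e-ass}, for $\sigma=2^{-j}$,
\begin{equation}\label{e-roots}
\sum_{x\in N_j}|u_k(x)|^2\le Cr\max(1,r/\sigma)^D\,\E(u_k).
\end{equation}
On each tree of size greater than $s$, take the function that decreases linearly from $1$ to $0$ over a length comparable to $s$ of the initial segment, vanishes on the rest of that segment, and is constant on the side branches. Its energy is at most $C/s$, and its support has mass at most $Cs^\df$. Multiply $u_k$ by this function on these trees, and call the result $\tilde u$. By \eqref{e-roots} and $D<\df$,
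\[
\E(u_k-\tilde u)\le C(r/s)\E(u_k),\qquad\norm{\tilde u}_2^2\le Cs^\df r\,\E(u_k).
\]
Now \eqref{e-kf} settles the case $s>r$. All constants are independent of $i$ and $k$.

\emph{Conclusion.} By \eqref{e-schur} and \eqref{e-big}, the function $u=\sum_ku_k$ has $\Sq_1(u)\le C$ and $\E(u)\ge\varepsilon^2\Ar_i^2/4$. Letting $i\to\infty$, we see that $\E\le C\Sq_1$ fails. Since $A$ is scalar, $\Sq_1^*(u)=\Sq_1(\bar u)$. So $\Sq_1\le C\E$ fails as well, by \eqref{e-dual}. Finally, if $\operatorname{Dom}(L^{1/2})$ were equal to $\F$, the closed graph theorem and \ref{PI} would give $\Sq_1\le C\E$. \qed

\begin{remark}
The space constructed above is not self-similar. We do not know whether \eqref{K} holds on the Sierpi\'nski carpet, where Theorem \ref{t-log} is the best we can prove. The proof of Theorem \ref{t-pcf} breaks down there because the harmonic functions on a cell form a space of infinite dimension.
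\end{remark}

\end{document}
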